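\documentclass[11pt]{article}

\title{Symplectic embeddings of star-shaped domains\\ and links of Reeb orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\op}{\operatorname}
\newcommand{\wt}{\widetilde}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\maketitle

\begin{abstract}
We give a necessary and sufficient condition, in terms of closed Reeb orbits, for a disjoint union of generic star-shaped domains in $\R^4$ to embed symplectically into another such domain, up to arbitrarily small rescaling. The condition is that there exist symplectic curves in $\C^2$ whose singularities are cones over equidistributed Reeb orbits of the source, and whose link at infinity consists of equidistributed Reeb orbits of the target. This extends the relation between ball packings and plane curves with multiple points to domains with no symmetry or convexity. As a consequence, every smooth star-shaped domain has a sequence of transverse links whose cobordism relations determine the optimal embedding constant between any two such domains.
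\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{A motivating question}

Many symplectic invariants of a domain in $\R^4$ are built from the closed Reeb orbits on its boundary. Hutchings \cite{zeta} assembles their actions and Lefschetz signs into a zeta function, and shows that it depends only on the interior of the domain. The ECH capacities \cite{qech} are certain sums of actions which are monotone under symplectic embeddings.

Neither invariant decides whether one domain embeds into another. The zeta function of a toric domain sees only two numbers \cite{zeta}. ECH capacities give the complete answer for two ellipsoids \cite{hofer}, and more generally for a concave toric source and a convex toric target \cite{cg}, but they fail to do so for a polydisk and a ball \cite{hindlisi}. Beyond the toric case there are important embedding constructions, such as those of Edtmair \cite{edt1,edt2}, but to our knowledge no general criterion.

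\begin{question}
\label{q}
Is there a condition on the closed Reeb orbits of two star-shaped domains in $\R^4$ which is both necessary and sufficient for one to embed symplectically into the other?
\end{question}

We give such a condition. It uses the way the orbits are knotted and linked.

\subsection{Links of Reeb orbits}

Let $\lambda_0=\frac12\sum(x_i\,dy_i-y_i\,dx_i)$ on $\R^4=\C^2$, and let $\xi$ be the kernel of $\lambda_0$ on the unit sphere $S^3$. By a {\bf contact form\/} we always mean $\lambda=f\lambda_0|_{S^3}$ with $f>0$ smooth. The map $(\sigma,y)\mapsto (e^{\sigma}f(y))^{1/2}y$ identifies $(\R\times S^3,e^\sigma\lambda)$ with $(\C^2\setminus\{0\},\lambda_0)$. The set $\{\sigma\le0\}$, together with the origin, is the {\bf star-shaped domain\/} $X(\lambda)$. If $X=X(\lambda)$ and $r>0$, we write $rX=X(r\lambda)$.

If $X$ is a finite disjoint union of star-shaped domains and $X'$ is a star-shaped domain, define the {\bf embedding constant\/}
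\[
c(X,X')=\inf\{r>0\mid X \text{ embeds symplectically into } rX'\}.
\]
By scaling, this is continuous in the $C^0$ topology on the contact forms.

Let $R$ be the Reeb vector field of $\lambda$. An {\bf orbit set\/} is a finite formal sum $\alpha=\sum m_\gamma\gamma$ of simple closed orbits of $R$, with positive integer coefficients. We also regard $\alpha$ as a measure on $S^3$, by giving each orbit its time measure.

\begin{definition}
A sequence of orbit sets $(\alpha_n)_{n\ge1}$ is {\bf equidistributed\/} if the measures $\alpha_n/n$ converge weakly to $\lambda\wedge d\lambda$.
\end{definition}

Irie \cite{irie} proved that for a $C^\infty$ residual set of contact forms, $\lambda\wedge d\lambda$ is a weak limit of finite positive combinations of closed orbits. After rounding the coefficients, we see that a generic star-shaped domain has an equidistributed sequence.

Transverse links in $(S^3,\xi)$ will be oriented so that contact forms are positive on them. The bundle $\xi$ has a trivialization, unique up to homotopy, which gives every transverse knot a {\bf global framing\/}.

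\begin{definition}
The {\bf link\/} $K(\alpha)$ of an orbit set $\alpha$ is the transverse link obtained by replacing each $\gamma$ with $m_\gamma$ nearby parallel copies, in the global framing. It is well defined up to transverse isotopy.
\end{definition}

The cone $\{ty\mid t>0,\ y\in K\}$ over a transverse link $K$ is a symplectic surface in $\C^2$.

\begin{definition}
\label{def:curve}
Let $K_1,\ldots,K_N$ and $K'$ be nonempty transverse links. We write
\[
(K_1,\ldots,K_N)\prec K'
\]
if there are distinct points $p_i\in\C^2$ and a connected, properly embedded symplectic surface $Z\subset\C^2\setminus\{p_1,\ldots,p_N\}$ such that:
\begin{itemize}
\item Near $p_i$, the surface $Z$ is the translate by $p_i$ of the cone over $K_i$.
\item Near infinity, $Z$ is the cone over $K'$.
\end{itemize}
We call $Z$ a {\bf symplectic curve\/} with singularities $K_i$ and link at infinity $K'$.
\end{definition}

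For $N=1$, the relation $K\prec K'$ says that there is a connected symplectic cobordism between the two links in the symplectization, as studied by Etnyre and Golla \cite{hats}. The relation depends only on transverse isotopy classes; see Lemma~\ref{lem:basic}. In particular it involves no contact forms, areas, or sizes.

\subsection{The embedding criterion}

\begin{theorem}
\label{thm:main}
(proved in \S\ref{sec:proofs})
Let $X_1,\ldots,X_N$ and $X'$ be star-shaped domains in $\R^4$, with equidistributed sequences $(\alpha_{1,n}),\ldots,(\alpha_{N,n})$ and $(\alpha'_n)$. Write $X=\coprod_iX_i$. Let $m,n\to\infty$ with $m/n\to r\in(0,\infty)$, and consider the relation
\begin{equation}
\label{eqn:main}
\big(K(\alpha_{1,n}),\ldots,K(\alpha_{N,n})\big)\prec K(\alpha'_m).
\end{equation}
\begin{description}
\item{(a)} If $r>c(X,X')$, then \eqref{eqn:main} holds for all sufficiently large $n$.
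\item{(b)} If $r<c(X,X')$, then \eqref{eqn:main} fails for all sufficiently large $n$.
\end{description}
\end{theorem}

This answers Question~\ref{q} for generic domains, up to arbitrarily small rescaling. Any equidistributed sequences can be used. If we allow orbits of nearby flows, then genericity is not needed.

\begin{corollary}
\label{cor:all}
(proved in \S\ref{sec:proofs})
One can assign to every star-shaped domain $X\subset\R^4$ a sequence of transverse links $K_n(X)$, which are links of orbit sets of domains converging to $X$ in $C^\infty$, with the following property. For any $X$ and $X'$, if $m,n\to\infty$ with $m/n\to r\in(0,\infty)$, then $K_n(X)\prec K_m(X')$ eventually holds when $r>c(X,X')$, and eventually fails when $r<c(X,X')$.
\end{corollary}

\begin{remark}
For large $n$, the link $K(\alpha_n)$ is the binding of an open book supporting $\xi$, by Proposition~\ref{prop:linking}. The transverse isotopy class of such a binding is determined by its oriented smooth link type \cite{giroux,evhm}. Thus \eqref{eqn:main} depends only on the smooth link types involved.
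\end{remark}

\begin{remark}
Theorem~\ref{thm:main} is not an algorithm. In (a), the size of $n$ that our proof needs depends on the geometry of an embedding. We also make no claim when $r=c(X,X')$. Part (b) does have a quantitative form: a single curve gives an embedding with an explicit constant, see Proposition~\ref{prop:inflation}.
\end{remark}

\subsection{Examples}

\begin{example}
For a ball of integer capacity $a$, one can take $\alpha_n$ to consist of $an$ distinct Hopf fibers. The cone over $K(\alpha_n)$ is then an ordinary multiple point. So when all of the domains are balls, Theorem~\ref{thm:main} is the familiar relation between ball packings and plane curves of given degree with given multiplicities; compare \cite{mp,biran,opshtein}.
\end{example}

\begin{example}
For an ellipsoid $E(a,b)$ with $a,b$ positive integers, one can take $K(\alpha_n)$ to be the torus link $T(an,bn)$. Let $N_0(a,b)\le N_1(a,b)\le\cdots$ list the nonnegative integer combinations of $a$ and $b$, with repetitions. By \cite{qech,hofer},
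\[
c(E(a,b),E(a',b'))=\sup_{k\ge1}\frac{N_k(a,b)}{N_k(a',b')}.
\]
This number is therefore the asymptotic threshold for $m/n$ above which $T(an,bn)\prec T(a'm,b'm)$. When $a'=b'$, it is described by the Fibonacci staircase of \cite{ms}.
\end{example}

\begin{remark}
The closest earlier work is that of Opshtein \cite{opshtein}, who relates ball and ellipsoid embeddings in closed four-manifolds to singular symplectic curves. McDuff and Siegel \cite{mcdsie} construct ellipsoid embeddings from cuspidal curves. In those settings the boundary dynamics is linear and the singularities are algebraic. Symplectic surfaces joining Reeb orbits in the complement of a toric embedding are studied in \cite{anchored}. The new point here is that, for a flow with arbitrary dynamics, equidistributed orbits supply the correct singularity type, and that a curve can be made to have exactly this type.
\end{remark}

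\subsection{Outline of the rest of the paper}

Section~\ref{sec:prelim} collects some constructions of symplectic cobordisms, including one from surfaces of section. Section~\ref{sec:linking} shows that every Reeb trajectory winds around $K(\alpha_n)$ at a rate close to $n$. Section~\ref{sec:inflation} uses this to turn curves into embeddings, by inflation. Section~\ref{sec:donaldson} turns embeddings into curves. There we use Donaldson's method, which gives little control over the boundary of the curve, and then correct the boundary with surfaces of section. Section~\ref{sec:proofs} combines these results.

\section{Preliminaries on symplectic curves}
\label{sec:prelim}

\subsection{Isotopy and composition}

Let $B_v$ be a smooth family of transverse links, parametrized by $u$, and let $g$ be a function of $\sigma$. On the surface $\bigcup_\sigma\{\sigma\}\times B_{g(\sigma)}$ in $\R\times S^3$, the symplectic form is
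\begin{equation}
\label{eqn:trace}
e^\sigma\big(\lambda(\partial_uB)+g'(\sigma)\,d\lambda(\partial_vB,\partial_uB)\big)\,d\sigma\wedge du.
\end{equation}
The following lemma is standard; compare \cite[\S2]{hats}.

\begin{lemma}
\label{lem:basic}
\begin{description}
\item{(a)} The relation $\prec$ depends only on the transverse isotopy classes of the links.
\item{(b)} If $L_i\prec K_i$ for each $i$, if $(K_1,\ldots,K_N)\prec K'$, and if $K'\prec L'$, then $(L_1,\ldots,L_N)\prec L'$. This still holds if the middle curve is allowed to be disconnected.
\item{(c)} In Definition~\ref{def:curve}, it suffices that $Z$ be the cone over $K_i$ in some Darboux chart centered at $p_i$.
\end{description}
\end{lemma}

\begin{proof}
(a) By \eqref{eqn:trace}, the trace of a sufficiently slow transverse isotopy is symplectic. Insert such traces in the conical ends.

(b) Rescale and translate the curves so that their conical parts overlap, and take the union. By Stokes' theorem, each component of the middle curve is unbounded. So each component is joined to the connected curve from $K'$ to $L'$, and the union is connected.

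(c) A symplectomorphism germ fixing a point is the germ of a Hamiltonian diffeomorphism supported in an arbitrarily small neighborhood of that point. Use such diffeomorphisms to turn the charts into translations.
\end{proof}

\subsection{Cobordisms from surfaces of section}

If $s$ is a complex-valued function, write $d\phi_s=\frac1{2\pi}d\arg s$ where $s\neq0$.

A closed integral $1$-form which is positive on a flow gives a cross section, as in \cite{fried}. The next lemma lifts such a section to a symplectic cobordism. It allows positivity to fail near the boundary, so the boundary need not consist of Reeb orbits.

\begin{lemma}
\label{lem:section}
Let $\lambda$ be a contact form. Let $K_+$ and $K_-$ be disjoint nonempty transverse links, and let $\theta$ be a closed $1$-form on their complement. Suppose that $K_\pm$ have disjoint closed tubular neighborhoods $N_\pm$, with fibrations
\[
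s_\pm:N_\pm\longrightarrow\{z\in\C\mid |z|\le2\eta_\pm\},\qquad s_\pm^{-1}(0)=K_\pm,
\]
whose derivatives preserve orientation on $\xi$. Assume that:
\begin{description}
\item{(i)} $\theta\mp d\phi_{s_\pm}$ extends smoothly over $K_\pm$.
\item{(ii)} $\theta(R)>0$ outside the sets $\{|s_\pm|<\eta_\pm\}$.
\item{(iii)} $\pm\lambda\wedge d|s_\pm|\wedge\theta>0$ on $N_\pm\setminus K_\pm$.
\end{description}
Then $K_-\prec K_+$.
\end{lemma}

Note that (i) implies (iii) sufficiently close to $K_\pm$.

\begin{proof}
By (i), $\theta$ has period $\pm1$ on each meridian. Meridians generate the homology of the link complement, so $\theta$ is the derivative of a map to $\R/\Z$. By (ii) and (iii), this map is a submersion, and so is its restriction to each torus on which $|s_\pm|$ is constant. Hence it is a fibration. A fiber $F$ is connected, because a meridian maps with degree $\pm1$. By (i), the closure of $F$ is a smooth surface with boundary $K_+\cup K_-$, and $|s_\pm|$ is a collar coordinate on it.

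Orient $F$ so that a $2$-form $\Omega$ is positive on $F$ exactly when $\Omega\wedge\theta>0$. The graph over $F$ of a function $\sigma$ is then symplectic in $\R\times S^3$ provided that
\begin{equation}
\label{eqn:graph}
(d\sigma\wedge\lambda+d\lambda)\wedge\theta>0.
\end{equation}
Take $\sigma=\pm u_\pm(|s_\pm|)$ on $N_\pm$ and $\sigma=0$ elsewhere, where $u_\pm$ is nonincreasing and vanishes near $2\eta_\pm$. The left side of \eqref{eqn:graph} becomes
\[
|u_\pm'|\,\big(\pm\lambda\wedge d|s_\pm|\wedge\theta\big)+\theta(R)\,\lambda\wedge d\lambda.
\]
This is positive outside $\{|s_\pm|<\eta_\pm\}$. Inside these sets, (i) and (iii) give a constant $C$ such that the form in parentheses is at least $(C|s_\pm|)^{-1}\lambda\wedge d\lambda$, while $|\theta(R)|\le C/|s_\pm|$. So \eqref{eqn:graph} holds everywhere if $|u'_\pm|>C^2$ on $(0,\eta_\pm]$.

Choose such $u_\pm$ so that its graph joins smoothly onto a vertical ray over $0$. Then the graph of $\sigma$ joins smoothly onto an upward half cylinder over $K_+$ and a downward half cylinder over $K_-$. This is the required curve.
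\end{proof}

\section{Linking with equidistributed orbits}
\label{sec:linking}

Write $\lambda_\C=\frac12(x\,dy-y\,dx)$, where $z=x+iy$.

\begin{definition}
A link $K$ of Reeb orbits of $\lambda$ is {\bf flat\/} if each component has tubular coordinates $(t,z)\in\R/T\Z\times D$, where $D\subset\C$ is a disk about $0$, such that:
\begin{itemize}
\item The component is $\{z=0\}$, and $\lambda=dt+\lambda_\C$.
\item The coordinates induce the global framing.
\end{itemize}
A {\bf linking form\/} for a flat link $K$ is a closed $1$-form $\theta$ on $S^3\setminus K$ such that $\theta-d\phi_z$ extends smoothly over each component.
\end{definition}

In these coordinates $R=\partial_t$, so $\theta(R)$ extends to a smooth function on $S^3$. Each nearby circle $\{z=z_0\}$ is also flat, as one sees by translating $z$ and adding a linear function of $z$ to $t$.

\subsection{Flattening}

Fix a contact form $\lambda$ and a symplectic trivialization of $(\xi,d\lambda)$. Let $\gamma$ be a simple orbit with period $T$. The neighborhood theorem for transverse knots \cite[\S2.5]{geiges} gives coordinates $(t,z)\in\R/T\Z\times D$ in which $\gamma(t)=(t,0)$ and
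\[
\lambda=H^{-1}(dt+\lambda_\C)
\]
for a positive function $H$. We can arrange that the coordinate frame of $\xi$ along $\gamma$ is our fixed trivialization. Indeed, the theorem realizes any homotopy class of framing, and contact Hamiltonians quadratic in $z$ realize any homotopy of symplectic frames.

The vector field $R$ is the contact vector field of $dt+\lambda_\C$ with Hamiltonian $H$, so it depends linearly on $H$ and $dH$. Since $\gamma$ is a Reeb orbit, $H=1+O(|z|^2)$. The Hessian of $H$ along $\gamma$ generates the linearized flow in the fixed trivialization. It is therefore bounded by a constant which does not depend on $\gamma$.

Fix a cutoff function $\chi$ equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. For small $\rho>0$, replace $H$ by $1+\chi(|z|/\rho)(H-1)$. Doing this along each orbit in a finite set $\Gamma$ gives a contact form $\wt\lambda$, which we call a {\bf flattening\/} of $\lambda$ along $\Gamma$ of thickness $\rho$. The orbits in $\Gamma$ keep their parametrizations and are flat for $\wt\lambda$. As $\rho\to0$ with $\Gamma$ fixed, the bound on the Hessian shows that:
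\begin{description}
\item{(F)} $\wt\lambda\to\lambda$ and $\wt R\to R$ uniformly, and the Lipschitz constant of $\wt R$ is eventually bounded by a number $L$ which does not depend on $\Gamma$.
\end{description}

\subsection{The linking estimate}

\begin{proposition}
\label{prop:linking}
Given a contact form $\lambda$ and $\epsilon>0$, there is a weak neighborhood $\mathcal U$ of the measure $\lambda\wedge d\lambda$ with the following property. Let $\Gamma$ be a finite set of simple orbits, and let $\wt\lambda$ be a sufficiently thin flattening along $\Gamma$. Let $\alpha$ be an orbit set supported on $\Gamma$ with $\alpha/n\in\mathcal U$. Then:
\begin{description}
\item{(a)} $K(\alpha)$ is represented by a flat link for $\wt\lambda$ which has a linking form $\theta$ with
\[
|\theta(\wt R)-n|\le\epsilon n.
\]
The representatives for two such orbit sets can be chosen to be disjoint.
\item{(b)} There is a constant $M$, depending on $\alpha$ and $\wt\lambda$, such that for every integer $\ell\ge1$, the link $K(\ell\alpha)$ has a flat representative $K$ with a linking form $\theta$ satisfying
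\[
|\theta(\wt R)-\ell n|\le\epsilon\ell n,\qquad |\theta|\le M\big(\ell+\op{dist}(\cdot,K)^{-1}\big).
\]
Moreover, $K$ has length at most $M\ell^{-1/2}$ in each ball of radius $\ell^{-1/2}$.
\end{description}
\end{proposition}

\begin{remark}
This rests on the principle, going back to Arnold \cite{arnold}, that action is linking with the Liouville measure; see also \cite{ghys,bhs}. Colin, Dehornoy, Hryniewicz and Rechtman \cite{cdhr} used that principle together with Irie's theorem to construct Birkhoff sections. We need a two-sided pointwise version.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop:linking}.]
Write $\mu=\lambda\wedge d\lambda$. There are four steps.

{\em Step 1.\/} The Gauss formula on $S^3\subset\R^4$, see \cite{dg}, expresses the linking number of disjoint closed curves $x(t)$ and $y(t')$ as
\[
\iint\Phi(x,y)\det(x,\dot x,y,\dot y)\,dt\,dt',
\qquad
\Phi=\frac{(\pi-d)\cos d+\sin d}{4\pi^2\sin^3d}.
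\]
Here $d$ is the spherical distance from $x$ to $y$. The function $\Phi$ is smooth off the diagonal and is $O(d^{-3})$. Integrating over $y\in\gamma$ alone gives a $1$-form $G_\gamma$ on $S^3\setminus\gamma$. Its integrals over loops are linking numbers, so it is closed. Put $G_\alpha=\sum m_\gamma G_\gamma$.

Define $G_\mu$ in the same way, replacing $\dot y$ by $R(y)$ and integrating against $\mu$. This form is smooth, because the kernel is integrable and rotation invariant. For any smooth knot $\gamma$, symmetry of the kernel and Stokes' theorem give
\[
\int_\gamma G_\mu=\int_{S^3}G_\gamma\wedge d\lambda=\int_\gamma\lambda.
\]
Hence $G_\mu=\lambda+dh$ for a smooth function $h$.

{\em Step 2.\/} We claim that if $\mathcal U$ is small and the flattening is thin, then $G_\alpha(\wt R)/n$ is uniformly as close as we like to $G_\mu(R)$.

Let $v$ denote $R$ or $\wt R$. By (F), the constants $C$ and $t_0$ below can be chosen to depend only on $\lambda$. Given $x\in S^3$ and a small $\delta>0$, take the disk of radius $C\delta$ through $x$ orthogonal to $v(x)$. Flowing it for times $|t|\le t_0$ gives an embedded flow box $Q$ which contains the $\delta$-ball about $x$.

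Let $y(t)$ be a trajectory in $Q$ with $y(0)$ on the disk, and put $b=|y(0)-x|$. Then $|y(t)-x|$ is comparable to $b+|t|$. Also,
\[
\det(x,v(x),y,v(y))=\det\big(x,\,v(x),\,y-x-tv(x),\,v(y)-v(x)\big).
\]
The third column is $O(b+t^2)$, and the fourth is $O(b+|t|)$. Therefore
\begin{equation}
\label{eqn:near}
\int_{-t_0}^{t_0}\big|\Phi(x,y)\det(x,v(x),y,v(y))\big|\,dt\le C\int_{-t_0}^{t_0}\frac{b+t^2}{(b+|t|)^2}\,dt\le C.
\end{equation}
So for a $v$-invariant measure $\nu$, the part of the Gauss integral at $x$ which comes from the $\delta$-ball is at most $C\nu(Q)$.

For a thin flattening, $Q$ lies within distance $C\delta$ of a segment of the $R$-trajectory through $x$. This neighborhood has $\mu$-measure $O(\delta^2)$. If $\mathcal U$ is small enough in terms of $\delta$, then its measure with respect to $\alpha/n$ is also $O(\delta^2)$, uniformly in $x$. Thus the parts of both integrals near $x$ are $O(\delta^2)$.

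Now multiply the kernel by a continuous cutoff which vanishes near the diagonal and equals $1$ where $d\ge\delta$. For $v=R$, the resulting integrands form a compact family of continuous functions of $y$, parametrized by $x$. By (F), replacing $R$ with $\wt R$ changes them by a uniformly small amount. So their integrals against $\alpha/n$ and $\mu$ are uniformly close when $\mathcal U$ is small. This proves the claim.

It follows that we can arrange for the closed form $\vartheta=G_\alpha-n\,dh$ to satisfy
\begin{equation}
\label{eqn:rate}
|\vartheta(\wt R)-n|\le\epsilon n\quad\text{on } S^3\setminus\Gamma.
\end{equation}

{\em Step 3.\/} On the punctured flat tube around $\gamma\in\Gamma$, write
\[
\vartheta=m_\gamma\,d\phi_z+a_\gamma\,dt+df.
\]
The constant $a_\gamma$ is the average of $\vartheta(\wt R)$ over a closed orbit in the tube. Subtract $d(\chi_1f)$, where $\chi_1(|z|)\in[0,1]$ is supported in the tube and equals $1$ near $\gamma$. Since $\chi_1$ is invariant under the flow, this replaces $\vartheta(\wt R)$ by a convex combination of itself and $a_\gamma$. So we may assume, keeping \eqref{eqn:rate}, that $\vartheta=m_\gamma\,d\phi_z+a_\gamma\,dt$ on $\{|z|\le2\rho_1\}$ for some $\rho_1>0$.

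{\em Step 4.\/} Choose distinct points $z_1,\ldots,z_{m_\gamma}$ with $|z_j|\le\rho_1/2$. The circles $\{z=z_j\}$, over all $\gamma$, form a flat representative of $K(\alpha)$. Define
\[
\theta=a_\gamma\,dt+\sum_jd\phi_{z-z_j}\quad\text{on }\{|z|\le\rho_1\}.
\]
Outside these tubes, define
\[
\theta=\vartheta+\frac1{2\pi}\,d\Big(\chi_2(|z|)\sum_j\arg(1-z_j/z)\Big),
\]
where $\chi_2$ equals $1$ near $\rho_1$ and vanishes near and beyond $2\rho_1$. The two definitions match, and $\theta(\wt R)=\vartheta(\wt R)$. Since the points $z_j$ were arbitrary, this proves (a).

For (b), apply the same construction to $\ell\vartheta$, using $\ell m_\gamma$ points whose mutual distances are at least a fixed multiple of $\ell^{-1/2}$. The length bound is then clear. After the closest point is omitted, comparison with an area integral gives $\sum_j|z-z_j|^{-1}=O(\ell)$. This gives the bound on $|\theta|$.
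\end{proof}

\begin{corollary}
\label{cor:compare}
With $\epsilon$ and $\mathcal U$ as above, let $\alpha_\pm$ be nonempty orbit sets with $\alpha_\pm/n_\pm\in\mathcal U$. If $(1+\epsilon)n_-<(1-\epsilon)n_+$, then $K(\alpha_-)\prec K(\alpha_+)$.
\end{corollary}

\begin{proof}
Flatten along all of the orbits involved, and take disjoint representatives with linking forms $\theta_\pm$ from Proposition~\ref{prop:linking}(a). Then $\theta_+-\theta_-$ is positive on $\wt R$. Apply Lemma~\ref{lem:section} with sufficiently small tubes.
\end{proof}

\section{From curves to embeddings}
\label{sec:inflation}

\begin{proposition}
\label{prop:inflation}
Let $K_1,\ldots,K_N,K'$ be flat links for contact forms $\lambda_1,\ldots,\lambda_N,\lambda'$. Suppose that they have linking forms with
\[
\theta_i(R_i)\ge A,\qquad \theta'(R')\le A',
\]
where $A,A'>0$. If $(K_1,\ldots,K_N)\prec K'$, then
\[
c\Big(\coprod_iX(\lambda_i),X(\lambda')\Big)\le A'/A.
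\]
\end{proposition}

The proof uses a version with boundary of the inflation procedure of Lalonde and McDuff; see \cite{inflation}. We also need the following theorem of Gromov and McDuff.

\begin{theorem}
\label{thm:gromov}
\cite[Thm.\ 9.4.2]{jhol}
Let $V$ be a connected symplectic four-manifold containing no symplectic sphere of square $-1$. Suppose that $V_0\subset V$ is compact, and that $\psi$ is a symplectomorphism from $V\setminus V_0$ to the complement of a compact star-shaped set in $\R^4$. Then for every neighborhood $U$ of $V_0$, there is a symplectomorphism $V\to\R^4$ which equals $\psi$ outside $U$.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:inflation}.]
Take a curve as in Definition~\ref{def:curve}. For $b$ large, let
\[
W=X(b\lambda')\setminus\bigcup_i\op{int}\big(p_i+X(b^{-1}\lambda_i)\big),
\]
with the standard symplectic form $\omega$. Let $Z$ be the part of the curve in $W$. It is compact and connected, and conical near $\partial W$.

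{\em Step 1.\/} We first describe a neighborhood of $Z$.

Near a component of $\partial Z$, we have
\[
e^\sigma(dt+\lambda_\C(z))=e^\sigma dt+\lambda_\C(w),\qquad w=e^{\sigma/2}z.
\]
So a neighborhood of $Z$ there is a symplectic product of $Z$ with the $w$-disk, and $\partial W$ is a union of fibers.

These coordinates trivialize the normal bundle of $Z$ over $\partial Z$, by the global framing. Its relative Euler number is $-\chi(Z)$. To see this, note that the Liouville direction and a global frame of $\xi$ trivialize $\det_\C TW$ over $\partial W$. This trivialization extends over $W\subset\C^2$, because $H^1(\partial W)=0$. Hence the relative Euler numbers of $TZ$ and of the normal bundle sum to zero, and the first is $\chi(Z)$.

Since $Z$ is connected and has at least two boundary components, $-\chi(Z)\ge0$. So the normal circle bundle has a connection form $\psi$, with integral $1$ on the fibers and equal to $d\phi_w$ near $\partial Z$, such that $d\psi=-F$ for a nonnegative $2$-form $F$ on $Z$. By the symplectic neighborhood theorem, relative to the boundary, we can identify a neighborhood of $Z$ with a disk bundle $\{q\le q_0\}$ so that
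\[
\omega=\omega|_Z+d(q\psi)=(\omega|_Z-qF)+dq\wedge\psi.
\]
Here $q$ is $\pi$ times the squared norm in the fiber, and $\omega|_Z-q_0F>0$.

{\em Step 2.\/} We now inflate.

Let $g(q)$ be nonincreasing, equal to $1$ near $0$ and to $0$ near $q_0$. The form
\[
\tau=-d(g\psi)=gF-g'\,dq\wedge\psi
\]
extends to a smooth closed form on $W$. Comparing with the formula for $\omega$, we see that $\epsilon\omega+\tau$ is symplectic for every $\epsilon>0$.

On the $i^{th}$ inner boundary component, $\tau$ is the derivative of the smooth $1$-form $\beta_i=\theta_i-g\,d\phi_w$. Here $d\beta_i$ is a nonnegative function times $d\lambda_i$, and $\beta_i(R_i)=\theta_i(R_i)$. Define $\beta'$ on the outer boundary in the same way. The restrictions of $\epsilon\omega+\tau$ to the boundary components then have primitives
\[
\eta_i=\epsilon b^{-1}\lambda_i+\beta_i,\qquad\eta'=\epsilon b\lambda'+\beta'.
\]
Given $A''>A'$, choose $\epsilon$ small enough that
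\begin{equation}
\label{eqn:ends}
\eta_i(R_i)>A,\qquad\eta'(R')<A''.
\end{equation}

{\em Step 3.\/} Finally, we restore the original boundaries.

Suppose that $\nu_0$ and $\nu_1$ are $1$-forms on $S^3$ whose derivatives are positive functions times $d\lambda$, and that $(\nu_1-\nu_0)(R)>0$. Put $\nu_v=(1-v)\nu_0+v\nu_1$. Regarded as a $1$-form on $[0,1]\times S^3$, this has a symplectic derivative, because the square of the derivative is
\[
2\,dv\wedge(\nu_1-\nu_0)\wedge\big((1-v)\,d\nu_0+v\,d\nu_1\big)>0.
\]
By \eqref{eqn:ends}, we obtain symplectic collars from $A\lambda_i$ to $\eta_i$, and from $\eta'$ to $A''\lambda'$.

Two symplectic manifolds can be glued along oppositely oriented boundary components on which their symplectic forms agree, by the neighborhood theorem for hypersurfaces. Glue in this way the domains $X(A\lambda_i)$, the inner collars, $(W,\epsilon\omega+\tau)$, the outer collar, and $\R^4\setminus\op{int}X(A''\lambda')$. The result is diffeomorphic to $\R^4$, so it contains no sphere of square $-1$. By Theorem~\ref{thm:gromov}, the union $\coprod_iX(A\lambda_i)$ embeds into any neighborhood of $X(A''\lambda')$. Now rescale, and let $A''\to A'$.
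\end{proof}

\section{From embeddings to curves}
\label{sec:donaldson}

\subsection{Approximately holomorphic functions}

Let $(W,d\lambda_W)$ be a compact exact symplectic four-manifold such that $\lambda_W$ restricts to a contact form on $\partial W$, with kernel $\xi$. Let $J$ be a compatible almost complex structure preserving $\xi$. Norms in this subsection refer to the associated metric. For real $k>0$, consider the connection $\nabla=d-2\pi ik\lambda_W$ on the trivial line bundle. Let $\partial s$ and $\bar\partial s$ denote the complex linear and antilinear parts of $\nabla s$.

\begin{lemma}
\label{lem:donaldson}
There is an absolute constant $C_0$ with the following property. Let $(W,\lambda_W,J)$ be as above. Let $L_k\subset\partial W$ be links whose lengths in balls of radius $k^{-1/2}$ are $O(k^{-1/2})$. Then for all sufficiently large $k$, there is a smooth function $s:W\to\C$ such that:
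\begin{description}
\item{(i)} $|\nabla s|\le C_0\sqrt k$.
\item{(ii)} $|\bar\partial s|<|\partial s|$ along $s^{-1}(0)$.
\item{(iii)} $\det(ds|_\xi)\ge k/C_0$ at each point of $\partial W$ where $|s|\le1/C_0$.
\item{(iv)} $|s|\ge k^{-1/4}$ on $L_k$.
\end{description}
\end{lemma}

Properties (i) and (ii) are due to Donaldson \cite{donaldson}, and transversality along a contact structure as in (iii) is developed in \cite{imp,mohsen}. We also need (iv), and it is important that $C_0$ does not depend on $J$. We therefore give a proof. It uses Donaldson's peak sections, with the Lov\'asz local lemma \cite[Ch.\ 5]{as} in place of his iteration. That lemma concerns finitely many events, each of probability at most $P$ and each mutually independent of all but at most $D$ others. It says that if $eP(D+1)\le1$, then with positive probability none of them occurs.

\begin{proof}
Enlarge $W$ slightly, and multiply the metric by $k$. All norms and distances in this proof refer to the rescaled metric. We fix a large number $S$, to be chosen below, and then let $k\to\infty$. The letter $C$ denotes absolute constants.

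{\em Step 1.\/} At each $p\in W$, take a Darboux chart $x$ centered at $p$ in which $J(p)$ is standard. By compactness, these charts can be chosen with uniform bounds. Put $y=\sqrt k\,x$. After a change of gauge, $\nabla=d-2\pi i\lambda_0(y)$. On any fixed ball in the coordinate $y$, the metric and $J$ converge smoothly to the standard ones as $k\to\infty$, uniformly in $p$.

For the standard structure, the sections $e^{-\pi|y|^2/2}$, $y_1e^{-\pi|y|^2/2}$ and $y_2e^{-\pi|y|^2/2}$ are holomorphic. Multiply them by a cutoff function of $|y|/S$ which equals $1$ for $|y|\le S/2$ and $0$ for $|y|\ge S$. Call the resulting sections $\sigma_{p,0},\sigma_{p,1},\sigma_{p,2}$.

Let $p$ range over a maximal $1$-separated subset of $W$, and set
\[
s=\sum_{p,j}a_{p,j}\sigma_{p,j},
\]
where the $a_{p,j}$ are independent and uniformly distributed in the unit disk. For large $k$, the Gaussian decay gives
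\begin{equation}
\label{eqn:bounds}
|s|+|\nabla s|+|\nabla^2s|\le C,\qquad|\bar\partial s|\le Ce^{-S}
\end{equation}
for every choice of coefficients.

{\em Step 2.\/} Given $\eta\in(0,1)$, let $E_p$ be the event that one of the following holds at some point of $W$ within distance $1$ of $p$:
\begin{itemize}
\item $|s|+|\partial s|\le\eta$.
\item The point is in $\partial W$, and $|s|+\big|\partial s|_\xi\big|\le\eta$.
\item The point is in $L_k$, and $|s|\le k^{-1/4}$.
\end{itemize}
Fix a point of this ball, and condition on all coefficients other than $a_{p,0},a_{p,1},a_{p,2}$. The value of $(s,\partial s)\in\C^3$ at the point is an affine function of these three coefficients, and its linear part has an inverse of norm at most $C$. So at a fixed point, the three inequalities have probabilities at most $C\eta^6$, $C\eta^4$ and $Ck^{-1/2}$. The same is true if their right hand sides are multiplied by an absolute constant.

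By \eqref{eqn:bounds}, it suffices to test these weakened inequalities on nets of mesh $\eta$, $\eta$ and $k^{-1/4}$ respectively. These nets have $C\eta^{-4}$, $C\eta^{-3}$ and $O(k^{1/4})$ points. Hence for large $k$, the event $E_p$ has probability at most $C\eta$.

{\em Step 3.\/} The event $E_p$ involves only coefficients at points within distance $2S$ of $p$. So it is mutually independent of all but $CS^4$ of the other events. Take $\eta=(C_1S^4)^{-1}$ with $C_1$ a large absolute constant. By the local lemma, there are coefficients for which no $E_p$ occurs.

Finally, choose the absolute constant $S$ large enough that \eqref{eqn:bounds} gives $|\bar\partial s|\le\eta/4$. Where $|s|\le\eta/2$, we then have $|\partial s|\ge\eta/2$, and on $\partial W$ also $\big|\partial s|_\xi\big|\ge\eta/2$. Since $\nabla s=ds$ on $\xi$, undoing the rescaling gives (i)--(iv).
\end{proof}

\subsection{Correcting the boundary}

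\begin{proposition}
\label{prop:curve}
Suppose that $\coprod_iX(\lambda_i)$ embeds symplectically into $\op{int}X(\lambda')$. Let $\delta>0$. For a sequence of values $k\to\infty$, let $K_1,\ldots,K_N,K'$ be nonempty flat links for $\lambda_1,\ldots,\lambda_N,\lambda'$, depending on $k$, with linking forms satisfying
\[
\theta_i(R_i)\le(1-\delta)k,\qquad\theta'(R')\ge(1+\delta)k.
\]
Assume that these links have length $O(k^{-1/2})$ in balls of radius $k^{-1/2}$. Assume also that each linking form has norm $O(k)$ at distance at least $1/k$ from its link. Then $(K_1,\ldots,K_N)\prec K'$ for large $k$.
\end{proposition}

\begin{proof}
Let $W$ be the closure of the complement of the embedded domains in $X(\lambda')$. The domains are contractible, so there is a primitive $\lambda_W$ of the symplectic form which agrees near each boundary component with the radial Liouville form of the corresponding domain.

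{\em Step 1.\/} We choose $J$ so that the Reeb vector field is short.

Fix a compatible complex structure on $\xi$ over $\partial W$. There is a constant $M$ such that, at distance at least $1/k$ from the links, the restrictions of the linking forms to $\xi$ have norm at most $Mk$. Choose $\kappa$ with
\begin{equation}
\label{eqn:kappa}
0<\kappa<\frac{\delta}{4\pi C_0^3M}.
\end{equation}
Along $\partial W$ we have $TW=\xi\oplus\op{span}(\partial_\sigma,R)$. Extend the complex structure on $\xi$ by setting $JR=-\kappa^2\partial_\sigma$, and then extend $J$ compatibly over $W$. This gives $|R|=\kappa$.

Apply Lemma~\ref{lem:donaldson}, with $L_k$ the union of the given links, to obtain a function $s$.

{\em Step 2.\/} We obtain a curve with uncontrolled links.

By (ii) and (iii) of Lemma~\ref{lem:donaldson}, the set $s^{-1}(0)$ is a symplectic surface transverse to $\partial W$. It meets the boundary components in transverse links $B_1,\ldots,B_N,B'$. These are nonempty for large $k$. Indeed, if $s$ had no zero on a boundary component, then (iii) applied at a minimum of $|s|$ would give $|s|\ge1/C_0$ there. The identity
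\begin{equation}
\label{eqn:phase}
d\phi_s=k\lambda_W+\frac1{2\pi}\op{Im}\frac{\nabla s}{s}
\end{equation}
and (i) would then make the exact form $d\phi_s$ positive on $R$ throughout $S^3$, which is impossible.

Near $\partial W$, the surface is the trace of a transverse isotopy. Since $ds$ preserves orientation both on the symplectic normal bundle and on $\xi$, the expression \eqref{eqn:trace} is positive when $g'=1$. It is also positive when $g'=0$, and hence whenever $0\le g'\le1$. So we can slow the isotopy to a stop and continue the surface by cones. By Lemma~\ref{lem:basic}(a) and (c), we obtain a symplectic curve, possibly disconnected, with singularities $B_i$ and link at infinity $B'$.

{\em Step 3.\/} We show that $K_i\prec B_i$.

On the $i^{th}$ boundary component, we apply Lemma~\ref{lem:section} with $K_+=B_i$, $K_-=K_i$, $s_+=s$, and
\[
\theta=d\phi_s-\theta_i,\qquad\eta_+=\frac{C_0\kappa}{\delta\sqrt k}.
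\]
For large $k$ we have $2\eta_+<1/C_0$. So by Lemma~\ref{lem:donaldson}(iii), the set $N_+=\{|s|\le2\eta_+\}$ is a tubular neighborhood of $B_i$ fibered by $s$. By (i) and (iv) of that lemma, the distance from $N_+$ to $K_i$ is at least a fixed multiple of $k^{-3/4}$, and in particular at least $1/k$.

Where $|s|\ge\eta_+$, equation \eqref{eqn:phase} gives
\begin{equation}
\label{eqn:outside}
|d\phi_s(R)-k|\le\frac{C_0\kappa\sqrt k}{2\pi\eta_+}<\delta k.
\end{equation}
Hence $\theta(R)>0$ there. On $N_+\setminus B_i$, we evaluate on an oriented orthonormal basis of $\xi$ and use \eqref{eqn:kappa} to get
\begin{equation}
\label{eqn:inside}
d|s|\wedge d\phi_s=\frac{\det(ds|_\xi)}{2\pi|s|}\ge\frac{\delta k^{3/2}}{4\pi C_0^2\kappa}>C_0Mk^{3/2}\ge\big|d|s|\wedge\theta_i\big|.
\end{equation}
Thus $\lambda_i\wedge d|s|\wedge\theta>0$ on $N_+\setminus B_i$. For $N_-$ we take sufficiently thin flat tubes around $K_i$. All of the hypotheses of Lemma~\ref{lem:section} now hold.

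{\em Step 4.\/} On the outer boundary, take $K_+=K'$, $K_-=B'$, $s_-=s$, and $\theta=\theta'-d\phi_s$. The estimates \eqref{eqn:outside} and \eqref{eqn:inside} again verify the hypotheses of Lemma~\ref{lem:section}, so $B'\prec K'$. Lemma~\ref{lem:basic}(b) completes the proof.
\end{proof}

\begin{remark}
If one omits $\theta_i$ in Step 3, the surface of section is a page of the Giroux--Mohsen open book \cite{giroux}. Subtracting $\theta_i$ gives this page additional negative boundary along the prescribed Reeb orbits.
\end{remark}

\section{Proofs of the main results}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}.]
Write $X_i=X(\lambda_i)$ and $X'=X(\lambda')$.

(b) Suppose that \eqref{eqn:main} holds for infinitely many of the pairs $(m,n)$. Fix $\epsilon\in(0,1)$. For such a pair with $n$ large, and for all sufficiently thin flattenings along the orbits involved, Propositions~\ref{prop:linking}(a) and \ref{prop:inflation} give
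\[
c\Big(\coprod_iX(\wt\lambda_i),X(\wt\lambda')\Big)\le\frac{(1+\epsilon)m}{(1-\epsilon)n}.
\]
Let the thickness tend to $0$, then let $n\to\infty$, and then let $\epsilon\to0$. We obtain $c(X,X')\le r$.

(a) Choose $r_0$ with $c(X,X')<r_0<r$. Choose $\epsilon\in(0,\frac1{10})$ with
\begin{equation}
\label{eqn:slack}
(1-5\epsilon)r>(1+\epsilon)(1+10\epsilon)r_0.
\end{equation}
Let $\mathcal U_i$ and $\mathcal U'$ be the neighborhoods given by Proposition~\ref{prop:linking} for this $\epsilon$. Fix $n_0$ such that for all $n\ge n_0$, the orbit sets $\alpha_{i,n}$ and $\alpha'_n$ are nonempty, $\alpha_{i,n}/n\in\mathcal U_i$, and $\alpha'_n/n\in\mathcal U'$.

We first pass to multiples of the fixed orbit sets $\beta_i=\alpha_{i,n_0}$ and $\beta'=\alpha'_{n_0}$. Put
\[
\ell=\left\lceil\frac{(1+3\epsilon)n}{n_0}\right\rceil,\qquad
\ell'=\left\lfloor\frac{(1-3\epsilon)m}{n_0}\right\rfloor,\qquad
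k=(1+10\epsilon)n.
\]
For large $n$, Corollary~\ref{cor:compare} gives
\begin{equation}
\label{eqn:outer}
K(\alpha_{i,n})\prec K(\ell\beta_i),\qquad K(\ell'\beta')\prec K(\alpha'_m).
\end{equation}

Next, fix flattenings $\wt\lambda_i$ and $\wt\lambda'$ along $\beta_i$ and $\beta'$, independently of $n$. Take them thin enough that Proposition~\ref{prop:linking} applies and that $\coprod_iX(\wt\lambda_i)$ embeds into $\op{int}X(r_0\wt\lambda')$. Take the representatives of $K(\ell\beta_i)$ and $K(\ell'\beta')$ given by Proposition~\ref{prop:linking}(b). A flat link for $\wt\lambda'$ is also flat for $r_0\wt\lambda'$, whose Reeb vector field is $\wt R'/r_0$. For large $n$, using \eqref{eqn:slack}, we have
\[
\theta_i(\wt R_i)\le(1+5\epsilon)n\le(1-\epsilon)k,\qquad
\theta'(\wt R'/r_0)\ge\frac{(1-5\epsilon)m}{r_0}\ge(1+\epsilon)k.
\]
Since $\ell$ and $\ell'$ are comparable to $k$, the remaining hypotheses of Proposition~\ref{prop:curve} also follow from Proposition~\ref{prop:linking}(b). Therefore
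\[
\big(K(\ell\beta_1),\ldots,K(\ell\beta_N)\big)\prec K(\ell'\beta')
\]
for large $n$. Combining this with \eqref{eqn:outer} by Lemma~\ref{lem:basic}(b) gives \eqref{eqn:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}.]
By Irie's theorem, there is a $C^\infty$ dense sequence of star-shaped domains $U_1,U_2,\ldots$, each of which has an equidistributed sequence. Write $L_n(U_l)$ for the corresponding links. By Theorem~\ref{thm:main}(a) and compactness of $[1/j,j]$, for each $j$ there is a number $n_j$ such that $L_n(U_l)\prec L_m(U_{l'})$ whenever
\[
l,l'\le j,\qquad m,n\ge n_j,\qquad c(U_l,U_{l'})+1/j\le m/n\le j.
\]
Given $X$, choose $j(n)\to\infty$ so slowly that $n\ge j(n)\,n_{j(n)}$ for large $n$. Then choose $l(n)\le j(n)$ with $U_{l(n)}\to X$, and define
\[
K_n(X)=L_n(U_{l(n)}).
\]
Let $U$ be one of the domains $U_l$, and let $m/n\to r$. By continuity of $c$, we have for large $n$ that
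\begin{equation}
\label{eqn:fixed}
K_n(X)\prec L_m(U)\ \text{ if } r>c(X,U),\qquad
L_n(U)\prec K_m(X)\ \text{ if } r>c(U,X).
\end{equation}

Suppose that $r>c(X,X')$. Choose $U$ so close to $X$ that $c(X,U)\,c(U,X')<r$. Composing two of the relations \eqref{eqn:fixed} gives $K_n(X)\prec K_m(X')$ for large $n$.

Suppose instead that $K_n(X)\prec K_m(X')$ for infinitely many $n$. Given $\epsilon>0$, let $U$ and $U'$ be members of the dense sequence which are sufficiently close to $X$ and $X'$. Then \eqref{eqn:fixed} gives
\[
L_{\lfloor n/(1+\epsilon)\rfloor}(U)\prec K_n(X)\prec K_m(X')\prec L_{\lceil(1+\epsilon)m\rceil}(U')
\]
for infinitely many $n$. By Theorem~\ref{thm:main}(b), $c(U,U')\le(1+\epsilon)^2r$. Letting $U\to X$, $U'\to X'$ and $\epsilon\to0$ gives $c(X,X')\le r$.
\end{proof}

\end{document}
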